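\documentclass[a4paper]{amsart}

\usepackage{amssymb,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Lg}{Lg}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Rp}{\mathrm{R}}
\newcommand{\ca}{$C^*$-algebra}

\numberwithin{equation}{section}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{rmks}[lma]{Remarks}
\newtheorem{qst}[lma]{Question}
\newtheorem{exa}[lma]{Example}

\title{Real rank of matrix algebras and tensor products}
\author{Claude}
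\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L05, 46L85; Secondary 46L06, 46L80}
\keywords{$C^*$-algebras, dimension theory, real rank, nonstable $K$-theory}

\begin{document}

\begin{abstract}
We characterize the real rank of the matrix algebras over a unital \ca{}~$A$ by a density condition in $A$ itself, and we deduce that $\rr(M_k(A))\leq\rr(A)\leq(2k-1)\rr(M_k(A))$ for every \ca{}.
We then prove the product inequality $\rr(A\otimes B)\leq\rr(A)+\rr(B)$ for arbitrary $A$ and for every $B$ whose irreducible representations are finite-dimensional.

The same methods show that every unital \ca{} $A$ with real rank zero satisfies $\pi_1(U(A))\cong K_0(A)$, and that $\pi_j(U(A))\to K_{j+1}(A)$ is bijective for all $j\geq1$ exactly when $A$ has no finite-dimensional representations.
No assumption on simplicity, stable rank or comparison is needed.
\end{abstract}

\maketitle

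\section{Introduction}

A compact, Hausdorff space $X$ satisfies $\dim(X)\leq n$ precisely when every map $X\to\RR^{n+1}$ can be pushed off the origin by an arbitrarily small perturbation.
Brown and Pedersen \cite{BroPed91} turned this into a definition for unital \ca{s}.
Call a tuple $(z_1,\ldots,z_m)$ in $A$ \emph{unimodular} if $\sum_j z_j^*z_j$ is invertible.
The \emph{real rank} $\rr(A)$ is the least $n$ for which the unimodular tuples are dense in $A_\sa^{n+1}$.
Its model was Rieffel's \emph{stable rank} $\sr(A)$, the least $s$ for which they are dense in $A^s$; see \cite{Rie83}.

Real rank zero is very well studied, but few permanence properties are available for the higher values.
Extensions were taken up by Thiel in \cite{Thi23}, which prompted this paper.
Here we address two other basic constructions: matrix algebras and tensor products.

For the stable rank, matrices are governed by the formula
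\[
\sr(M_k(A))=\left\lceil \frac{\sr(A)-1}{k}\right\rceil+1
\]
of Vaserstein and Rieffel \cite{Vas71,Rie83}.
For the real rank, it is known that the value zero passes to matrices \cite{BroPed91}, and Beggs and Evans \cite{BegEva91} proved that
\begin{equation}\label{eq:BE}
\rr(M_k(C(X)))=\left\lceil \frac{\dim(X)}{2k-1}\right\rceil .
\end{equation}
Brown \cite{Bro16} extended this computation to large classes of CCR algebras.
For general $A$, we know of no earlier proof that $\rr(M_2(A))\leq\rr(A)$, or even that $\rr(M_2(A))$ is finite whenever $\rr(A)$ is.
One difficulty is that $\rr(M_k(A))$ is not a function of $\rr(A)$ and $k$; see Example~\ref{exa:noFormula}.
Our first result shows that there is nevertheless an exact reduction to $A$, once self-adjoint and arbitrary entries are allowed in the same tuple.

\begin{thmIntro}[\ref{thm:matrix}, \ref{thm:matrixBounds}]\label{thmA}
Let $A$ be a unital \ca{}, let $k\geq1$ and $n\geq0$.
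Then $\rr(M_k(A))\leq n$ if and only if the unimodular tuples are dense in
\[
A_\sa^{n+1}\times A^{(k-1)n}.
\]
For every \ca{} $A$, the sequence $(\rr(M_k(A)))_k$ is nonincreasing, and
\[
\left\lceil\frac{\rr(A)}{2k-1}\right\rceil
\leq\rr(M_k(A))
\leq\min\left\{\rr(A),\left\lceil\frac{2\sr(A)-1}{2k-1}\right\rceil\right\}.
\]
\end{thmIntro}

It follows that finiteness of the real rank is a Morita invariant of unital \ca{s}; see Corollary~\ref{cor:Morita}.

\medskip

The product theorem $\dim(X\times Y)\leq\dim(X)+\dim(Y)$ suggests the inequality $\rr(A\otimes B)\leq\rr(A)+\rr(B)$.
Kodaka and Osaka \cite{KodOsa95} showed that it fails in general, even for nuclear \ca{s}.
Nagisa, Osaka and Phillips \cite{NagOsaPhi01} proved it when $B$ is commutative.
Going further requires Theorem~\ref{thmA}, which is already needed for $B=M_2(\CC)$.

\begin{thmIntro}[\ref{thm:product}]\label{thmB}
Let $A$ be any \ca{}, and let $B$ be a \ca{} whose irreducible representations are finite-dimensional.
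Then
\[
\rr(A\otimes B)\leq\rr(A)+\rr(B).
\]
\end{thmIntro}

The second ingredient is Theorem~\ref{thm:functions}, which compares $A$ with $C(X,A)$.
It says that an additional self-adjoint entry pays for one dimension of $X$, while an additional arbitrary entry pays for two.
The factor two accounts for the denominator $2k-1$ in~\eqref{eq:BE}.

\medskip

These results are new for algebras with real rank zero as well, and there they determine homotopy groups of the unitary group $U(A)$.
Stabilization gives natural maps $\pi_j(U(A))\to K_{j+1}(A)$, and it is a central problem of nonstable $K$-theory to decide when they are bijective \cite{Rie87,Tho91}.
For $j=0$, even injectivity can fail for simple \ca{s} \cite{Tom26}, but Lin \cite[Lemma~2.2]{Lin96} showed that it holds under real rank zero.
Zhang computed all the groups $\pi_j(U(A))$ for simple, nonelementary \ca{s} with real rank zero that have stable rank one \cite{Zha91} or are purely infinite \cite{Zha01}.
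In positive degrees, we remove all of these additional hypotheses.

\begin{thmIntro}[\ref{thm:unitary}]\label{thmC}
Let $A$ be a unital \ca{} with real rank zero, and let $l\geq1$.
Then the natural map $\pi_j(U(A))\to K_{j+1}(A)$ is bijective for $j=1,\ldots,2l-1$ if and only if every irreducible representation of $A$ has dimension at least~$l$.
\end{thmIntro}

Thus $\pi_1(U(A))\cong K_0(A)$ for every such $A$.
If $A$ has no finite-dimensional representations, for instance if it is simple and infinite-dimensional, then $\pi_j(U(A))$ is $K_0(A)$ for odd $j$ and $K_1(A)$ for even $j\geq2$.

\subsection*{Conventions}

We write $\NN=\{0,1,2,\ldots\}$ and $I=[0,1]$.
The real rank and stable rank of a nonunital \ca{} $A$ are those of its unitization $\widetilde A$.
The real rank of an ideal or a quotient of $A$ is at most $\rr(A)$; see \cite[Th\'eor\`eme~1.4]{Elh95}.
Real rank zero passes to hereditary sub-\ca{s}, and these have approximate units of projections; see \cite[Theorem~2.6, Corollary~2.8]{BroPed91}.

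We set $M_\infty(A):=\bigcup_N M_N(A)$, and $1_s$ denotes the unit of $M_s(A)$, with $1_0=0$.
For projections, $p\precsim q$ denotes Murray--von Neumann subequivalence, and $p^{\oplus k}$ is the direct sum of $k$ copies of $p$.
Tensor products are minimal.

\section{Mixed tuples}

In this section, we introduce a family of density conditions that contains the definitions of both the real and the stable rank.
We then show that density always comes with a linear estimate; see Lemma~\ref{lma:gap}.

\begin{dfn}\label{dfn:R}
Let $A$ be a unital \ca{}, let $r\in\NN$, and let $p,e\in M_\infty(A)$ be projections.
Set
\[
Z_r(p,e):=\big(pM_\infty(A)p\big)_\sa^r\times eM_\infty(A)p .
\]
We regard $z=(a_1,\ldots,a_r;x)\in Z_r(p,e)$ as a column, so that $z^*z=\sum_j a_j^2+x^*x$ and $\|z\|=\|z^*z\|^{1/2}$.
We call $z$ \emph{unimodular} if $z^*z$ is invertible in $pM_\infty(A)p$.
We say that $A$ has property $\Rp(p;r,e)$ if the unimodular tuples are dense in $Z_r(p,e)$.

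For $p=1$ and $e=1_s$, we write $Z(r,s)=A_\sa^r\times A^s$ and $\Rp(r,s)$.
\end{dfn}

Thus $\rr(A)\leq n$ means $\Rp(n+1,0)$, and $\sr(A)\leq s$ means $\Rp(0,s)$.
Property $\Rp(p;r,p^{\oplus s})$ for $A$ is the same as property $\Rp(r,s)$ for $pM_\infty(A)p$.

\begin{pgr}
Suppose that $p\in M_N(A)$.
By a \emph{vector} we mean a unit vector in $pH^N$, where $H$ carries some unital representation of $A$.
The \emph{gap} $\gamma(z)$ is the infimum of $\|z\xi\|$ over all vectors $\xi$.
Its square is the least spectral value of $z^*z$, and by the GNS construction the infimum is attained.
Hence $z$ is unimodular if and only if $\gamma(z)>0$, if and only if $z$ has no \emph{null vector}, that is, no vector $\xi$ with $z\xi=0$.

We have $|\gamma(z)-\gamma(z')|\leq\|z-z'\|$, so the unimodular tuples form an open set.
For compact $X$, a tuple over $C(X,A)$ is unimodular if and only if each of its values is.
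\end{pgr}

\begin{rmks}\label{rmk:basic}
(1)
Property $\Rp(p;r,e)$ depends only on the equivalence classes of $p$ and $e$.
It implies $\Rp(p;r',e')$ whenever $r\leq r'$ and $e\precsim e'$, since adding entries preserves unimodularity.

(2)
Property $\Rp(r,s+1)$ implies $\Rp(r+2,s)$.
Indeed, combine two self-adjoint entries $a,b$ into $a+ib$, perturb, and take real and imaginary parts.
A vector annihilated by both parts is annihilated by the perturbed entry.
If $A$ is commutative, then the converse holds as well.

(3)
Let $A\to B$ be a unital surjection.
The induced map on tuples is surjective and hence open.
Thus, if $B$ has $\Rp(r,s)$, then the tuples over $A$ with unimodular image form a dense, open set.
\end{rmks}

For the stable rank, estimates of the following kind come from polar decompositions; compare \cite{FarRor17}.
Since these do not respect self-adjointness, we use congruences.

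\begin{lma}\label{lma:gap}
Let $A$ be a unital \ca{} with $\Rp(r,s)$, and set $\kappa:=1/(r+3)$.
For every $z\in Z(r,s)$ and $\delta>0$, there exists $z'\in Z(r,s)$ with $\|z'-z\|\leq\delta$ and $\gamma(z')\geq\kappa\delta$.
\end{lma}
\begin{proof}
We first explain how to double a gap.
Let $y=(a_1,\ldots,a_r;x)$ satisfy $\gamma(y)\geq\eta>0$.
Set $h:=(y^*y)^{1/2}$ and $v:=\max\{1,2\eta h^{-1}\}$, using functional calculus.
Then $1\leq v\leq2$, $hv\geq2\eta$, and $\|y(v-1)\|=\|h(v-1)\|\leq\eta$.
Set
\[
y':=(va_1v,\ldots,va_rv;xv).
\]
Since $v\geq1$, we have $\|y'\xi\|\geq\|yv\xi\|=\|hv\xi\|\geq2\eta$ for every vector $\xi$.
Further, $va_jv-a_j=va_j(v-1)+(v-1)a_j$ and $\|(v-1)a_j\|=\|a_j(v-1)\|\leq\eta$.
Therefore $\gamma(y')\geq2\eta$ and $\|y'-y\|\leq(r+2)\eta$.

Now choose a unimodular $y$ with $\|y-z\|\leq\kappa\delta$, and choose $N\geq1$ with $\gamma(y)\geq2^{-N}\kappa\delta$.
Double the gap $N$ times, with $\eta=2^{-N}\kappa\delta,\ldots,2^{-1}\kappa\delta$.
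The resulting tuple has gap at least $\kappa\delta$, and its distance to $z$ is at most $\kappa\delta+(r+2)\kappa\delta=\delta$.
\end{proof}

\section{The real rank of matrix algebras}

In this section, we prove Theorem~\ref{thmA}.
As in \cite{Vas71,Rie83}, the idea is Gaussian elimination.
For self-adjoint tuples, row operations cannot be separated from column operations, and a unimodular column need not contain a pivot.
We get around this by using that $c+i$ is invertible for every self-adjoint $c$.

\begin{lma}\label{lma:elim}
Let $A$ be a unital \ca{}, let $n\in\NN$, and let $p,q,e\in M_\infty(A)$ be projections with $pq=0$.
\begin{enumerate}
\item
If $A$ has $\Rp(p+q;n+1,e)$, then it has $\Rp(p;n+1,q^{\oplus n}\oplus e)$.
\item
If $A$ has $\Rp(p;n+1,q^{\oplus n}\oplus e)$ and $\Rp(q;n+1,p^{\oplus n}\oplus e)$, then it has $\Rp(p+q;n+1,e)$.
\end{enumerate}
\end{lma}
\begin{proof}
Set $M:=M_\infty(A)$.
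Given $z=(a_0,\ldots,a_n;x)\in Z_{n+1}(p+q,e)$, write
\[
a_j=\begin{pmatrix}b_j&y_j^*\\ y_j&c_j\end{pmatrix},\qquad
x=\begin{pmatrix}x_p&x_q\end{pmatrix}
\]
with respect to $p$ and $q$, and set
\[
\Phi_p(z):=(b_0,\ldots,b_n;y_1,\ldots,y_n,x_p),\qquad
\Phi_q(z):=(c_0,\ldots,c_n;y_1^*,\ldots,y_n^*,x_q).
\]
These are the two block columns of $z$, with $y_0$ and $y_0^*$ left out.
The maps $\Phi_p$ and $\Phi_q$ are bounded, real-linear surjections onto $Z_{n+1}(p,q^{\oplus n}\oplus e)$ and $Z_{n+1}(q,p^{\oplus n}\oplus e)$, and so they are open.

For $w\in qMp$, the element $V:=p+q+w$ is invertible in $(p+q)M(p+q)$.
The map
\[
z\mapsto z\cdot V:=(V^*a_0V,\ldots,V^*a_nV;xV)
\]
is a linear homeomorphism that preserves unimodularity in both directions.
It replaces $y_0$ by $y_0+c_0w$.

(1)
Given $\zeta\in Z_{n+1}(p,q^{\oplus n}\oplus e)$, choose $z$ with $\Phi_p(z)=\zeta$, $y_0=0$ and $c_0=q$.
Let $z'$ be a unimodular tuple close to $z$, with blocks $y_j'$ and $c_j'$.
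Then $c_0'$ is invertible and $w:=-(c_0')^{-1}y_0'$ is small.
Hence $z'\cdot V$ is unimodular and close to $z$, and the off-diagonal block of its first entry vanishes.
A null vector of $\Phi_p(z'\cdot V)$ would therefore be a null vector of $z'\cdot V$.
Thus $\Phi_p(z'\cdot V)$ is a unimodular tuple close to $\zeta$.

(2)
Let $z\in Z_{n+1}(p+q,e)$.
Since $\Phi_q$ is open, we may assume that $\Phi_q(z)$ is unimodular.
Set $h:=\Phi_q(z)^*\Phi_q(z)$ and
\[
\omega:=(c_0+iq)a_0+\sum_{j=1}^n qa_j^2+x_q^*x\in qM(p+q).
\]
Then $\omega q=h+ic_0$.
This element is invertible in $qMq$, since its real part $h$ is positive and invertible.
Set $w:=-(h+ic_0)^{-1}\omega p$ and $V:=p+q+w$.
Then $\omega Vp=0$ and $\omega Vq=\omega q$.

It suffices to approximate $z':=z\cdot V$ by unimodular tuples.
For a tuple $\tilde z=(\tilde a_0,\ldots,\tilde a_n;\tilde x)$, set
\[
\Omega(\tilde z):=(c_0+iq)\tilde a_0+\sum_{j=1}^n qa_j(V^*)^{-1}\tilde a_j+x_q^*\tilde x .
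\]
Using that $qV^*=q$, we get $\Omega(z')=\omega V$.
Thus $\Omega(z')p=0$, and $\Omega(z')q$ is invertible.

Choose $\tilde z$ close to $z'$ such that $\Phi_p(\tilde z)$ is unimodular.
Then $\Omega(\tilde z)q$ is invertible, and
\[
t:=-(c_0+iq)^{-1}\Omega(\tilde z)p\in qMp
\]
is small.
Replace $\tilde a_0$ by $\tilde a_0+t+t^*$.
This changes neither $\Phi_p(\tilde z)$ nor $\Omega(\tilde z)q$, and it achieves $\Omega(\tilde z)p=0$.

If $\xi$ were a null vector of $\tilde z$, then $0=\Omega(\tilde z)\xi=\Omega(\tilde z)q\xi$, and so $q\xi=0$.
Then $\xi$ would be a null vector of $\Phi_p(\tilde z)$, which is impossible.
Hence $\tilde z$ is unimodular.
\end{proof}

\begin{thm}\label{thm:matrix}
Let $A$ be a unital \ca{}, let $k\geq1$ and $n\in\NN$.
Then $\rr(M_k(A))\leq n$ if and only if $A$ has $\Rp(n+1,(k-1)n)$.
\end{thm}
\begin{proof}
We show by induction on $k$ that, for every $s\in\NN$, property $\Rp(1_k;n+1,1_s)$ is equivalent to $\Rp(n+1,s+(k-1)n)$.
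The theorem is the case $s=0$.

There is nothing to prove for $k=1$.
For $k\geq2$, write $1_k=p+q$ with $p\sim1$ and $q\sim1_{k-1}$.
The condition $\Rp(p;n+1,q^{\oplus n}\oplus1_s)$ is $\Rp(n+1,s+(k-1)n)$.
By the induction hypothesis, applied with $s+n$ in place of $s$, the condition $\Rp(q;n+1,p^{\oplus n}\oplus1_s)$ is equivalent to it as well.
Now apply Lemma~\ref{lma:elim}.
\end{proof}

\begin{lma}\label{lma:unitization}
Let $A$ be a nonunital \ca{}.
Then $\rr(M_k(\widetilde A))=\rr(M_k(A))$.
\end{lma}
\begin{proof}
Set $n:=\rr(M_k(A))$.
Since $M_k(A)$ is an ideal in $M_k(\widetilde A)$, we only need to prove $\rr(M_k(\widetilde A))\leq n$, and we may assume that $n$ is finite.
If $n=0$, then $A$ has real rank zero, and Theorem~\ref{thm:matrix} applies to $\widetilde A$.

Let $n\geq1$, and let $\pi\colon M_k(\widetilde A)\to M_k(\CC)$ be the quotient map.
Consider a self-adjoint tuple $(a_0,\ldots,a_n)$ over $M_k(\widetilde A)$.
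After a small perturbation, $\pi(a_0)$ is invertible.
For $i\neq j$ and $t\in M_k(\CC)_\sa$, replacing $a_j$ by $a_j+a_ita_i$ is a homeomorphism of the space of tuples that does not change null vectors.
By such moves with $i=0$, we arrange that $\pi(a_1)=1$ and $\pi(a_j)=0$ for $j\geq2$.
By one more move with $i=1$, we arrange that $\pi(a_0)=0$.
The resulting tuple lies in $M_k(A)+\CC1$, and so it is a limit of unimodular tuples.
Hence, so is the tuple we started with.
\end{proof}

\begin{thm}\label{thm:matrixBounds}
Let $A$ be a \ca{}, and let $k\geq1$.
Then:
\begin{enumerate}
\item $\rr(M_{k+1}(A))\leq\rr(M_k(A))\leq\rr(A)$;
\item $\rr(A)\leq(2k-1)\rr(M_k(A))$;
\item $\rr(M_k(A))\leq\lceil(2\sr(A)-1)/(2k-1)\rceil$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{lma:unitization}, we may assume that $A$ is unital.
We use Theorem~\ref{thm:matrix} and Remarks~\ref{rmk:basic}.
Property $\Rp(n+1,(k-1)n)$ implies $\Rp(n+1,kn)$, which gives~(1).
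It also implies $\Rp(n+1+2(k-1)n,0)$, which gives~(2).

For~(3), let $s:=\sr(A)$ be finite, and let $n$ satisfy $(2k-1)n\geq2s-1$.
Set $j:=\min\{s,\lfloor(n+1)/2\rfloor\}$.
Then $2j\leq n+1$ and $s-j\leq(k-1)n$.
Thus $\Rp(0,s)$ implies $\Rp(2j,s-j)$, and hence $\Rp(n+1,(k-1)n)$.
\end{proof}

For $k=1$, statement~(3) is the inequality $\rr(A)\leq2\sr(A)-1$ from \cite{BroPed91}.

\begin{cor}\label{cor:Morita}
Let $A$ be a unital \ca{}, and let $p\in A$ be a projection with $1-p\precsim p^{\oplus k}$.
Then $\rr(M_{k+1}(pAp))\leq\rr(A)$, and hence $\rr(pAp)\leq(2k+1)\rr(A)$.

In particular, if two unital \ca{s} are Morita equivalent and one of them has finite real rank, then so does the other.
\end{cor}
\begin{proof}
Let $n:=\rr(A)$ be finite.
By Lemma~\ref{lma:elim}(1), $A$ has $\Rp(p;n+1,(1-p)^{\oplus n})$.
Hence $pAp$ has $\Rp(n+1,kn)$, and the inequalities follow from Theorems~\ref{thm:matrix} and~\ref{thm:matrixBounds}.
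For the last statement, note that a unital \ca{} that is Morita equivalent to $A$ is a corner of some $M_N(A)$ by a full projection.
\end{proof}

\begin{exa}\label{exa:noFormula}
By Remarks~\ref{rmk:basic}(2), $C(X)$ has $\Rp(r,s)$ if and only if $\dim(X)<r+2s$.
Thus Theorem~\ref{thm:matrix} contains~\eqref{eq:BE}, and the lower bound in Theorem~\ref{thmA} is attained for all values of $\rr(A)$ and $k$.

The algebras $A=C(I^3)$ and $B=M_2(C(I^9))$ both have real rank three, while $\rr(M_2(A))=1$ and $\rr(M_2(B))=2$.
\end{exa}

By Theorem~\ref{thm:matrixBounds}(3), we have $\rr(M_k(A))\leq1$ for $k\geq\sr(A)$.
We do not know if finite real rank is enough for such a conclusion.

\begin{qst}
Let $\rr(A)$ be finite.
Is $\rr(M_k(A))\leq1$ for large $k$?
\end{qst}

\section{Algebras of continuous functions}

In this section, we show how the properties $\Rp(r,s)$ pass from $A$ to $C(X,A)$; see Theorem~\ref{thm:functions}.
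The main task is to connect nearby unimodular tuples by short paths of unimodular tuples.
Throughout, we fix $r\geq1$ and set $\kappa:=1/(r+3)$.

We begin by splitting a perturbation into three pieces, each of which is invisible on one eigenspace of a given element.
Three pieces are needed because a self-adjoint entry has to be cut down from both sides.

\begin{lma}\label{lma:split}
Let $s\in\NN$, let $\rho>0$, and let $\lambda_0,\lambda_1,\lambda_2\in\CC$ be distinct.
Then there is a constant $C_0>0$ with the following property.
If $A$ is a unital \ca{} and $T\in A$ satisfies $\|T\|\leq\rho$, then every $d\in Z(r,s)$ is a sum $d=d_0+d_1+d_2$ in $Z(r,s)$ such that
\[
\|d_k\|\leq C_0\|d\|,\qquad
\|d_k\xi\|\leq C_0\|d\|\,\|(T-\lambda_k)\xi\|
\]
for $k=0,1,2$ and all vectors $\xi$.
\end{lma}
\begin{proof}
Let $\ell_0,\ell_1,\ell_2$ be the Lagrange polynomials for the points $\lambda_0,\lambda_1,\lambda_2$, and set $L_i:=\ell_i(T)$.
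Then $L_0+L_1+L_2=1$, and for $i\neq k$ the element $L_i$ is the product of $T-\lambda_k$ with a fixed polynomial in $T$.
For each entry $b$ of $d$, define the corresponding entry of $d_k$ as
\[
L_i^*bL_i+L_i^*bL_j+L_j^*bL_i,\qquad\text{where } i\equiv k+1,\ j\equiv k+2 \pmod 3.
\]
This is self-adjoint if $b$ is, and the three expressions add up to $b$.
The estimates follow since each term ends in $L_i$ or $L_j$.
\end{proof}

\begin{lma}\label{lma:jumps}
Let $s,\rho,\lambda_0,\lambda_1,\lambda_2$ be as in Lemma~\ref{lma:split}, and set $\lambda_3:=\lambda_0$.
Then there are constants $c,C>0$ with the following property.

Let $A$ be a unital \ca{} with $\Rp(r,s)$, and let $T\in A$ with $\|T\|\leq\rho$.
Let $\sigma_1,\sigma_2\in Z(r,s)$, and set $\sigma_0:=\sigma_3:=0$.
Let $\delta>0$, and let $z,z'\in Z(r,s)$ satisfy $\|z-z'\|\leq3\delta$ and $\gamma(z),\gamma(z')\geq\kappa\delta$.
Then there are tuples $z=u_0,u_1,u_2,u_3,u_4=z'$, all within distance $C\delta$ of $z$, such that for $k=0,1,2,3$:
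\begin{enumerate}
\item[(a)] $u_k+\sigma_k$ is unimodular;
\item[(b)] if $u$ lies on the segment $[u_k,u_{k+1}]$, then every null vector $\xi$ of $u+\sigma_k$ satisfies $\|(T-\lambda_k)\xi\|>c$.
\end{enumerate}
\end{lma}
\begin{proof}
Let $C_0$ be as in Lemma~\ref{lma:split}, and set $c:=\kappa^3/(96C_0)$ and $C:=9C_0+3$.
Split $z'-z=d_0+d_1+d_2$ as in that lemma, and set $\gamma_k:=(\kappa/4)^k\kappa\delta$.
Starting from $u_0:=z$, we apply Lemma~\ref{lma:gap} to $u_k+d_k+\sigma_{k+1}$ for $k=0,1,2$ and obtain $u_{k+1}$ with
\[
\|u_{k+1}-u_k-d_k\|\leq\gamma_k/4,\qquad
\gamma(u_{k+1}+\sigma_{k+1})\geq\gamma_{k+1}.
\]
This gives (a) and the bound on the distances.

Let $k\leq2$, let $u\in[u_k,u_{k+1}]$, and let $\xi$ be a vector with $\|(T-\lambda_k)\xi\|\leq c$.
Then $\|d_k\xi\|\leq3C_0c\delta=\gamma_2/2\leq\gamma_k/2$, and therefore
\[
\|(u+\sigma_k)\xi\|\geq\gamma_k-\gamma_k/4-\gamma_k/2>0 .
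\]
This proves (b) for $k\leq2$.
Finally, $\|u_3-z'\|\leq(\gamma_0+\gamma_1+\gamma_2)/4<\gamma(z')$, so all tuples in $[u_3,z']$ are unimodular.
\end{proof}

In the next result, it is important that $c'$ does not depend on $\delta$.

\begin{lma}\label{lma:interval}
Let $A$ be a unital \ca{} with $\Rp(r,s)$.
Let $y\colon I\to Z(r,s)$ and $T\colon I\to A$ be continuous, and let $\lambda\colon[0,2]\to\CC$ be continuous and injective.
Then there are $c',C'>0$ such that, for every $\delta>0$, there exist continuous maps $y'\colon I\to Z(r,s)$ and $\beta\colon I\to[0,2]$ with the following properties for all $t\in I$:
we have $\|y'(t)-y(t)\|\leq C'\delta$, and every null vector $\xi$ of $y'(t)$ satisfies
\[
\big\|\big(T(t)-\lambda(\beta(t))\big)\xi\big\|>c'.
\]
\end{lma}
\begin{proof}
Let $c,C$ be given by Lemma~\ref{lma:jumps} for $\lambda_k:=\lambda(k)$, $k=0,1,2$, and $\rho:=1+\sup_t\|T(t)\|$.
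Set $c':=c/2$ and $C':=C+2$.

Given $\delta$, choose $0=t_0<\cdots<t_N=1$ such that on each subinterval $y$ varies by at most $\delta$ and $T$ varies by at most $c/2$.
By Lemma~\ref{lma:gap}, there are $y_i$ with $\|y_i-y(t_i)\|\leq\delta$ and $\gamma(y_i)\geq\kappa\delta$.
Apply Lemma~\ref{lma:jumps} to $y_i$, $y_{i+1}$ and $T(t_i)$, with $\sigma_1=\sigma_2=0$.
On $[t_i,t_{i+1}]$, let $(y',\beta)$ run along the polygonal path with vertices
\[
(u_0,0),\ (u_1,0),\ (u_1,1),\ (u_2,1),\ (u_2,2),\ (u_3,2),\ (u_3,0),\ (u_4,0).
\]
While $\beta$ moves, $y'$ has no null vectors by~(a).
While $y'$ moves, the required estimate follows from~(b).
\end{proof}

The statement about $\Rp(r+1,s)$ in the next result is, for $s=0$, due to Nagisa, Osaka and Phillips \cite{NagOsaPhi01}.

\begin{prp}\label{prp:interval}
If a unital \ca{} $A$ has $\Rp(r,s)$, then $C(I,A)$ has $\Rp(r+1,s)$ and $\Rp(r,s+1)$.
\end{prp}
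\begin{proof}
Let $y\colon I\to Z(r,s)$ and $w\colon I\to A$ be continuous, and let $\varepsilon>0$.
Apply Lemma~\ref{lma:interval} with $T:=w$ and $\lambda(\beta):=\varepsilon\beta$.
The tuple $(y',w-\varepsilon\beta)$ has no null vectors at any point of $I$, and it is close to $(y,w)$ if $\varepsilon$ and $\delta$ are small.
If $w$ is self-adjoint, then so is $w-\varepsilon\beta$.
\end{proof}

So far, we have only used real shifts of the additional entry.
The next lemma uses its phase, and this is what pays for a second dimension.

\begin{lma}\label{lma:lastEntry}
Let $A$ be a unital \ca{} with $\Rp(r,s)$, and set $E:=C(I,A)$.
Let $y\in E_\sa^r\times E^s$, let $\rho,\varepsilon>0$, and let $w_0,w_1\in E$ satisfy $\|w_0\|,\|w_1\|\leq\rho$ and $\|w_0-w_1\|\leq\varepsilon$.
Assume that $(y,w_0)$ and $(y,w_1)$ are unimodular.
Then they are connected by a path of unimodular tuples in $E_\sa^r\times E^{s+1}$ that stays within distance $3(\varepsilon+\sqrt{2\rho\varepsilon})$ of $(y,w_0)$.
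\end{lma}
\begin{proof}
Step~1.
We deform $w_1$ so that it has the same modulus as $w_0$ on the null vectors of $y$.
Choose $\eta>0$ with $y^*y+w_i^*w_i\geq2\eta^2$ for $i=0,1$, and set
\[
g:=(1-\eta^{-2}y^*y)_+,\qquad m_i:=|w_ig| .
\]
Since $gy^*yg\leq\eta^2g^2$, we have $\eta^2g^2\leq m_i^2\leq\rho^2g^2$.
Thus $m_i\geq\eta g$, and the elements $g$, $m_0$ and $m_1$ generate the same hereditary sub-\ca{} $F\subseteq E$.
Moreover,
\[
\|m_0-m_1\|\leq\|m_0^2-m_1^2\|^{1/2}\leq\sqrt{2\rho\varepsilon}.
\]
Let $w_1g=vm_1$ be the polar decomposition in $E^{**}$.
For $b\in F$, we have $vb\in E$ and $(vb)^*(vb)=b^*b$.

For $\theta\in I$, consider $w_1+\theta v(m_0-m_1)\in E$.
If $\xi$ is a null vector of $y$, then $g\xi=\xi$, and hence
\[
\big\|\big(w_1+\theta v(m_0-m_1)\big)\xi\big\|
=\big\|\big((1-\theta)m_1+\theta m_0\big)\xi\big\|
\geq\eta\langle g\xi,\xi\rangle=\eta .
\]
Thus, with $w_2:=w_1+v(m_0-m_1)$, the segment from $(y,w_1)$ to $(y,w_2)$ consists of unimodular tuples.
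We have $\|w_2-w_0\|\leq\varepsilon+\sqrt{2\rho\varepsilon}$.

Note that $w_2=w_1(1-g)+vm_0$, that $\|vm_0\xi\|=\|w_0g\xi\|$, and that $(1-g)^2\leq\eta^{-2}y^*y$.
Therefore every vector $\xi$ satisfies
\begin{equation}\label{eq:modulus}
\big|\,\|w_2\xi\|-\|w_0\xi\|\,\big|\leq2\rho\eta^{-1}\|y\xi\| .
\end{equation}

Step~2.
We connect $w_0$ to $w_2$ along a curve in the complex line through them.
Choose $b\in E$ and a row $b'$ over $E$ with $bw_0+b'y=1$.
For $\theta\in I$ and $\beta\in[0,2]$, set
\[
\mu(\theta,\beta):=\theta+i\beta\theta(1-\theta),\qquad
\lambda(\beta):=1-\mu(\tfrac12,\beta)^{-1}.
\]
Then $|\mu|\leq2$, and $\lambda$ is continuous and injective.
Apply Lemma~\ref{lma:interval} to $y$, $T:=bw_2$ and $\lambda$.
We obtain $c'$ and $C'$, and for each $\delta>0$ we obtain $y'$ and $\beta$.
Define $W_\theta\in E$ by
\[
W_\theta(t):=\big(1-\mu(\theta,\beta(t))\big)w_0(t)+\mu(\theta,\beta(t))w_2(t).
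\]
Then $W_0=w_0$, $W_1=w_2$, and $\|W_\theta-w_0\|\leq2\|w_2-w_0\|$.

We claim that $(y',W_\theta)$ is unimodular for all $\theta\in I$, provided that $\delta$ is small enough.
Suppose that $\xi$ is a null vector of $(y'(t),W_\theta(t))$ for some $\theta$ and $t$.
We suppress $t$ and write $\mu=\mu(\theta,\beta(t))$.
The constants implied in $O(\delta)$ below do not depend on $\delta$, $\theta$, $t$ or $\xi$.

We have $\|y\xi\|\leq C'\delta$, and so $\|w_0\xi\|\geq\eta$ for small $\delta$.
In particular $\mu\neq0$, and
\[
w_2\xi=\zeta w_0\xi,\qquad\text{where }\zeta:=1-\mu^{-1}.
\]
By~\eqref{eq:modulus}, we get $|\zeta|=1+O(\delta)$.
Hence
\[
1-2\theta=|1-\mu|^2-|\mu|^2=|\mu|^2(|\zeta|^2-1)=O(\delta),
\]
and it follows that $\zeta=\lambda(\beta(t))+O(\delta)$.
Since $T\xi=\zeta bw_0\xi=\zeta(\xi-b'y\xi)$, we conclude that
\[
\big\|\big(T-\lambda(\beta(t))\big)\xi\big\|=O(\delta).
\]
For small $\delta$ this is at most $c'$, which contradicts $y'\xi=0$.
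This proves the claim.

For small $\delta$, the segments from $(y,w_0)$ to $(y',w_0)$ and from $(y',w_2)$ to $(y,w_2)$ also consist of unimodular tuples.
The path through $(y,w_0)$, $(y',w_0)$, $(y',w_2)$, $(y,w_2)$ and $(y,w_1)$ now has the required properties, once $C'\delta\leq\varepsilon$.
\end{proof}

\begin{prp}\label{prp:square}
If a unital \ca{} $A$ has $\Rp(r,s)$, then $C(I^2,A)$ has $\Rp(r,s+1)$.
\end{prp}
\begin{proof}
By Proposition~\ref{prp:interval}, the algebra $E:=C(I,A)$ has $\Rp(r,s+1)$.
Let $z\colon I\to E_\sa^r\times E^{s+1}$ be continuous, set $\rho:=4+\sup_t\|z(t)\|$, and let $0<\varepsilon\leq1$.
Let $c,C$ be given by Lemma~\ref{lma:jumps} for $s+1$, $\rho$ and $\lambda_k:=k\varepsilon$, $k=0,1,2$.
Choose $0<\delta\leq\varepsilon$ with $C\delta\leq\min\{c,\varepsilon\}$.

Choose $0=t_0<\cdots<t_N=1$ such that $z$ varies by at most $\delta$ on each subinterval.
By Lemma~\ref{lma:gap}, there are $z_i$ with $\|z_i-z(t_i)\|\leq\delta$ and $\gamma(z_i)\geq\kappa\delta$.
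Fix $i$, and let $T$ be the last entry of $z_i$.
Let $\sigma_k$ be the tuple whose last entry is $-\lambda_k$ and whose other entries are zero.
Apply Lemma~\ref{lma:jumps} over $E$ to $z_i$ and $z_{i+1}$, and let $u_0,\ldots,u_4$ be the resulting tuples.

Let $u\in[u_k,u_{k+1}]$.
Looking at the last entry, we see that a null vector $\xi$ of $u+\sigma_k$ would satisfy
\[
\|(T-\lambda_k)\xi\|\leq\|u-z_i\|\leq C\delta\leq c,
\]
contrary to~(b).
Thus the four segments $[u_k+\sigma_k,u_{k+1}+\sigma_k]$ consist of unimodular tuples.
The first starts at $z_i$, and the last ends at $z_{i+1}$.

The endpoint $u_{k+1}+\sigma_k$ of one segment and the starting point $u_{k+1}+\sigma_{k+1}$ of the next differ only in the last entry, and by at most $2\varepsilon$.
Both have norm at most~$\rho$, so we can connect them using Lemma~\ref{lma:lastEntry}.
We obtain a path of unimodular tuples from $z_i$ to $z_{i+1}$ that stays within distance $9\varepsilon+6\sqrt{\rho\varepsilon}$ of $z_i$.

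Parametrizing this path by $[t_i,t_{i+1}]$ for each $i$, we get a unimodular tuple over $C(I,E)=C(I^2,A)$ at distance at most $11\varepsilon+6\sqrt{\rho\varepsilon}$ from $z$.
Since $\rho$ does not depend on $\varepsilon$, this finishes the proof.
\end{proof}

\begin{thm}\label{thm:functions}
Let $A$ be a unital \ca{} with $\Rp(r,s)$, where $r\geq1$.
Let $m,l\in\NN$, and let $X$ be a compact, Hausdorff space with $\dim(X)\leq m+2l$.
Then $C(X,A)$ has $\Rp(r+m,s+l)$.
\end{thm}
\begin{proof}
If $X$ is a cube of dimension at most $m+2l$, then the result follows by repeated application of Propositions~\ref{prp:interval} and~\ref{prp:square}.
If $X$ is a finite simplicial complex, then for each closed simplex the tuples that are unimodular on it form a dense, open set, by Remarks~\ref{rmk:basic}(3).
The intersection of these sets is dense.

In general, let $z\colon X\to Z(r+m,s+l)$ be continuous, and let $\varepsilon>0$.
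Choose a finite open cover of $X$, on whose members $z$ varies by at most $\varepsilon$, such that the nerve $K$ has dimension at most $m+2l$.
A subordinate partition of unity gives a map $\varphi\colon X\to K$, and there is a piecewise affine map $z'\colon K\to Z(r+m,s+l)$ with $\|z'\circ\varphi-z\|\leq\varepsilon$.
Approximate $z'$ by a unimodular tuple and compose with $\varphi$.
\end{proof}

\section{The real rank of tensor products}

In this section, we combine Theorems~\ref{thm:matrix} and~\ref{thm:functions} to prove Theorem~\ref{thmB}.
We start with a version of the upper bound in~\eqref{eq:BE} with coefficients in an arbitrary \ca{}.

\begin{prp}\label{prp:BEcoeff}
Let $A$ be a unital \ca{}, let $X$ be a compact, Hausdorff space, and let $k\geq1$.
Then
\[
\rr\big(C(X,M_k(A))\big)\leq\max\left\{\rr(A),\left\lceil\frac{\rr(A)+\dim(X)}{2k-1}\right\rceil\right\}.
\]
\end{prp}
\begin{proof}
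Let $N$ denote the right hand side, which we may assume to be finite, and set $n:=\rr(A)$.
Then $N\geq n$ and $\dim(X)\leq(N-n)+2(k-1)N$.
Since $A$ has $\Rp(n+1,0)$, Theorem~\ref{thm:functions} shows that $C(X,A)$ has $\Rp(N+1,(k-1)N)$.
Now apply Theorem~\ref{thm:matrix}.
\end{proof}

The passage from trivial bundles to the general case follows the scheme of \cite[Section~3]{Bro16}.
Its last step is an instance of the countable sum theorem from \cite{BroPed09}.

\begin{thm}\label{thm:product}
Let $A$ and $B$ be \ca{s}, and assume that all irreducible representations of $B$ are finite-dimensional.
Then $\rr(A\otimes B)\leq\rr(A)+\rr(B)$.
\end{thm}
\begin{proof}
Since $A\otimes B$ is an ideal in the tensor product of the unitizations, we may assume that $A$ and $B$ are unital.
Set $n:=\rr(A)$ and $m:=\rr(B)$, and assume that both are finite.
Below, a tuple means a self-adjoint $(n+m+1)$-tuple.

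Let $B_k$ be the quotient of $B$ whose irreducible representations are those of dimension at most $k$, with $B_0=0$, and set $E_k:=A\otimes B_k$.
Since $B$ is of type~I, every irreducible representation of $A\otimes B$ factors through $A\otimes\pi(B)$ for an irreducible representation $\pi$ of $B$.
Hence a tuple over $A\otimes B$ is unimodular if and only if its image over each $A\otimes\pi(B)$ is.
The same holds for $B_k$ in place of $B$.

We show by induction that the unimodular tuples over $E_k$ are dense.
This is trivial for $k=0$, so let $k\geq1$.
The kernel $J$ of $B_k\to B_{k-1}$ is $k$-homogeneous.
By \cite{Fel61}, it is the algebra of sections vanishing at infinity of a locally trivial $M_k(\CC)$-bundle over a locally compact, Hausdorff space $X$.
If the bundle is trivial over a compact set $F\subseteq X$, then $C(F,M_k(\CC))$ is a quotient of $B_k$.
By~\eqref{eq:BE}, we get $\dim(F)\leq(2k-1)m$, and Proposition~\ref{prp:BEcoeff} gives
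\begin{equation}\label{eq:fibre}
\rr\big(C(F,M_k(A))\big)\leq n+m .
\end{equation}

Let $z$ be a tuple over $E_k$.
By the induction hypothesis, we may assume that its image over $E_{k-1}$ is unimodular.
The kernel of $E_k\to E_{k-1}$ is $A\otimes J$, since $B_k$ is nuclear.
Thus there are $\eta>0$ and $j\in(A\otimes J)_+$ with $z^*z\geq2\eta^2-j$.
As $\|j(x)\|$ vanishes at infinity, there is a compact set $L\subseteq X$ such that $\gamma(z(x))\geq\eta$ for $x\in X\setminus L$.

Cover $L$ by finitely many compact sets over which the bundle is trivial.
By~\eqref{eq:fibre} and Remarks~\ref{rmk:basic}(3), there are tuples $z'$ arbitrarily close to $z$ that are unimodular over each of these sets.
If $\|z'-z\|<\eta$, then $z'$ is also unimodular over $E_{k-1}$ and at every point of $X\setminus L$.
Hence $z'$ is unimodular, which completes the induction.

For each $k$, the tuples over $A\otimes B$ with unimodular image over $E_k$ now form a dense, open set.
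By Baire's theorem, the intersection of these sets is dense, and it consists of unimodular tuples.
\end{proof}

\begin{rmk}
The bound is attained for $A=C(I^n)$ and $B=C(I^m)$.
It passes to inductive limits:
if $B$ is an inductive limit of subhomogeneous \ca{s} with real rank at most $m$, then $\rr(A\otimes B)\leq\rr(A)+m$.
In particular, tensoring with an AF-algebra never increases the real rank.
\end{rmk}

In view of the examples in \cite{KodOsa95}, the following is the most that one can hope for in general.

\begin{qst}
Do all \ca{s} satisfy $\rr(A\otimes B)\leq\max\{1,\rr(A)+\rr(B)\}$?
\end{qst}

\section{Unitary groups of C*-algebras with real rank zero}

In this section, we prove Theorem~\ref{thmC}.
Tuples with a single self-adjoint entry play a special role, because for $n=0$ no additional rows appear in Lemma~\ref{lma:elim}.
We show that the corresponding density conditions allow us to compress families of unitaries.

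We write $U_n(A)$ for the unitary group of $M_n(A)$, and $U_n^0(A)$ for the component of the identity.
By Bott periodicity, $\varinjlim_n\pi_j(U_n(A))\cong K_{j+1}(A)$.
We let $f$ denote the column $(0,\ldots,0,1)$ in $A^{n+1}$.

\begin{lma}\label{lma:rr0}
Let $A$ be a unital \ca{} with real rank zero whose irreducible representations have dimension at least $l\geq1$.
Let $X$ be a compact, Hausdorff space with $\dim(X)\leq2l$.
Then $C(X,A)$ has $\Rp(1_N;1,1_n)$ for all $N,n\geq1$.
\end{lma}
\begin{proof}
Let $\mathcal P$ be the set of projections $p\in A$ with $p^{\oplus l}\precsim1$, and let $J$ be the ideal generated by $\mathcal P$.
Suppose that $J\neq A$.
Then $A/J$ has an irreducible representation of dimension at least $l$.
By Glimm's lemma (\cite[Proposition~4.10]{KirRor00}), there is a nonzero $\ast$-homomorphism $C_0((0,1])\otimes M_l(\CC)\to A/J$.
The domain is projective \cite{Lor97}, so this map lifts to $A$.
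We obtain $l$ pairwise orthogonal, equivalent positive elements in $A\setminus J$.
The hereditary sub-\ca{} generated by one of them has an approximate unit of projections, and hence contains a projection $p\notin J$.
But $p\in\mathcal P$, a contradiction.

Thus $J=A$, and so $1_N$ is subequivalent to a finite direct sum of projections from $\mathcal P$.
For $p\in\mathcal P$, the corner $pAp$ has $\Rp(1,0)$.
By Theorem~\ref{thm:functions}, $C(X,pAp)$ has $\Rp(1,l)$.
Since $p^{\oplus l}\precsim1_n$, it follows that $C(X,A)$ has $\Rp(p;1,1_n)$.
By Lemma~\ref{lma:elim}, the class of projections $q$ for which $C(X,A)$ has $\Rp(q;1,1_n)$ is closed under direct sums and subprojections.
Hence it contains $1_N$.
\end{proof}

The unitary $S(a,x)$ in the next proof is a value of Liv\v{s}ic's characteristic function, and the formula for products is the classical coupling of colligations; see \cite{Bro71}.

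\begin{lma}\label{lma:scattering}
Let $n\geq1$, and let $E$ be a unital \ca{} with $\Rp(1_N;1,1_n)$ for all $N\geq1$.
Then the unitaries $u\in U_{n+1}^0(E)$ for which the column $uf+f$ is unimodular are dense in $U_{n+1}^0(E)$.
\end{lma}
\begin{proof}
Consider pairs $(a,x)$, where $a\in M_N(E)_\sa$ for some $N$, where $x$ is an $(n+1)\times N$ matrix over $E$, and where $G:=(a+ix^*x)^{-1}$ exists.
Set
\[
S(a,x):=1-2ixGx^*\in M_{n+1}(E).
\]
Since $G-G^*=-2iG^*x^*xG=-2iGx^*xG^*$, this element is unitary.

We claim that every $u\in U_{n+1}^0(E)$ is of this form.
Given two pairs $(a_1,x_1)$ and $(a_2,x_2)$, set
\[
a:=\begin{pmatrix}a_1&ix_1^*x_2\\-ix_2^*x_1&a_2\end{pmatrix},\qquad
x:=\begin{pmatrix}x_1&x_2\end{pmatrix}.
\]
Then $a+ix^*x$ is upper triangular, with inverse
\[
\begin{pmatrix}G_1&-2iG_1x_1^*x_2G_2\\0&G_2\end{pmatrix},
\]
and therefore $S(a,x)=S(a_1,x_1)S(a_2,x_2)$.
Further, $S(a,1)=(a-i)(a+i)^{-1}$, so every unitary whose spectrum omits $1$ occurs.
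A unitary $v$ close to the identity is the product of the two such unitaries $-v$ and $-1$.
This proves the claim.

Let $u=S(a,x)$, and let $x^\flat$ consist of the first $n$ rows of $x$.
The map $S$ is continuous on its open domain.
Thus, after a small perturbation of $u$, we may assume that $(a;x^\flat)$ is unimodular.

Suppose that $uf+f$ has a null vector $\xi$.
Then $\zeta:=f\xi$ satisfies $u\zeta=-\zeta$, which means that $\zeta=x\eta$ for $\eta:=iGx^*\zeta$.
We get
\[
(a+ix^*x)\eta=ix^*\zeta=ix^*x\eta,
\]
and so $a\eta=0$.
Moreover, $x^\flat\eta=0$, since the first $n$ coordinates of $\zeta$ vanish.
As $\eta\neq0$, this contradicts the unimodularity of $(a;x^\flat)$.
\end{proof}

\begin{thm}\label{thm:unitary}
Let $A$ be a unital \ca{} with real rank zero, and let $l\geq1$.
Then the following are equivalent:
\begin{enumerate}
\item
Every irreducible representation of $A$ has dimension at least $l$.
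\item
The natural map $\pi_j(U(A))\to K_{j+1}(A)$ is bijective for $j=1,\ldots,2l-1$.
\end{enumerate}
If these conditions hold, then the map is also injective for $j=0$ and surjective for $j=2l$.
\end{thm}
\begin{proof}
Assume~(1), and let $n\geq1$.
Let $\Lg_{n+1}(A)$ be the set of unimodular columns in $A^{n+1}$.
The map $GL_{n+1}(A)\to\Lg_{n+1}(A)$, $g\mapsto gf$, is a Serre fibration whose fibre over $f$ deformation retracts onto $GL_n(A)$; see \cite{CorLar84}.
Hence $u\mapsto uf$ induces bijections
\[
\pi_j\big(U_{n+1}(A),U_n(A)\big)\to\pi_j\big(\Lg_{n+1}(A),f\big),\qquad j\geq1 .
\]
We show that these sets are trivial for $1\leq j\leq2l$.

Let $u\colon\DD^j\to U_{n+1}(A)$ map the boundary of the disc into $U_n(A)$ and the base point to~$1$.
Then $u$ belongs to $U_{n+1}^0(C(\DD^j,A))$.
By Lemmas~\ref{lma:rr0} and~\ref{lma:scattering}, there is a unitary $u'$ with $\|u'-u\|<1$ such that $u'f+f$ is unimodular.

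The segment from $uf$ to $u'f$ consists of unimodular columns, since $\gamma(uf)=1$.
So does the segment from $u'f$ to $f$.
Indeed, $u'f$ and $f$ are isometries, so $(1-\theta)u'f+\theta f$ can only have a null vector for $\theta=1/2$, and this has been excluded.
On the boundary of $\DD^j$, the resulting homotopy from $uf$ to $f$ stays in the open ball of radius one around $f$.
This ball is a convex subset of $\Lg_{n+1}(A)$, and so the class of $uf$ is trivial.

By the long exact sequence, $\pi_j(U_n(A))\to\pi_j(U_{n+1}(A))$ is injective for $0\leq j\leq2l-1$ and surjective for $1\leq j\leq2l$.
This holds for every $n\geq1$, which proves~(2) and the final statement.

Conversely, suppose that there is a surjection $A\to M_k(\CC)$ with $1\leq k<l$.
The composition
\[
\pi_{2k+1}(U(A))\to K_0(A)\to K_0(M_k(\CC))=\mathbb{Z}
\]
factors through the finite group $\pi_{2k+1}(U_k(\CC))$, and is therefore zero.
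The second map sends $[1]$ to $k$, so the first is not surjective.
Since $2k+1\leq2l-1$, condition~(2) fails.
\end{proof}

The statement for $j=0$ recovers Lin's theorem \cite[Lemma~2.2]{Lin96}.
Applying Theorem~\ref{thm:unitary} to $M_n(A)$, we see that the classical stable range for $U_n(\CC)$ remains valid, in positive degrees, over every algebra with real rank zero:

\begin{cor}
Let $A$ be a unital \ca{} with real rank zero.
Then $\pi_j(U_n(A))\cong K_{j+1}(A)$ for $1\leq j\leq2n-1$.
If $A$ has no finite-dimensional representations, then this holds for all $j,n\geq1$.
\end{cor}

Our method says nothing about surjectivity in degree zero, since Lemma~\ref{lma:scattering} only applies to the component of the identity.
Surjectivity is known when the projections over $A$ satisfy separative cancellation \cite{AraGooOMeRap00}.
The general case is a conjecture of Zhang, discussed in that paper:

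\begin{qst}
Let $A$ be a unital \ca{} with real rank zero.
Is the map $U(A)\to K_1(A)$ surjective?
\end{qst}

\end{document}
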